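\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{hyperref}

\newcommand{\Reals}{{\mathbb{R}}}
\newcommand{\Cmplx}{{\mathbb{C}}}
\newcommand{\Fock}{{\mathcal{F}}}
\newcommand{\Hil}{{\mathcal{H}}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\DeclareMathOperator{\Exp}{{{\mathbb{E}}}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The planar $\beta=4$ ensemble]{Clustering and Gaussian fluctuations for the planar $\beta=4$ ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
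We prove that the planar Coulomb gas at $\beta=4$, which is the bosonic Laughlin state, is a fluid. It converges in the
bulk to an isometry-invariant process, its correlations decay exponentially, and the numbers of points in one or more
regions have Gaussian fluctuations. The key step is a proof of the spectral gap conjecture for Haldane's Hamiltonian at
filling $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $dA=d^2z/\pi$. The planar $\beta$ ensemble with $n$ points is the point process on $\Cmplx$ defined by
\begin{equation}\label{E:law}
\Exp_n(f)=\frac1{Z_n}\int_{\Cmplx^n} f(z_1,\dots,z_n)\,|\Delta|^\beta\prod_{j=1}^n e^{-|z_j|^2}dA(z_j),
\qquad \Delta=\prod_{j<k}(z_j-z_k).
\end{equation}
It is also called the two-dimensional one-component plasma. The points fill a disc of radius $\sqrt{\beta n/2}$. When
$\beta=2$ they are the eigenvalues of a complex Gaussian matrix and the correlation functions are determinants,
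\cite{Gin}. Unlike on the circle or the line, no other temperature is known to be solvable. In particular, $\beta=4$ is
not the quaternionic Ginibre ensemble.

When $\beta=2m$ is an even integer, the density in \eqref{E:law} is $|\Psi_n|^2$, where
$$
\Psi_n=Z_n^{-1/2}\,\Delta^m\, e^{-\sum|z_j|^2/2}
$$
is Laughlin's wave function at filling $1/m$. His theory of the fractional quantum Hall effect, \cite{Lau}, rests on the
premise that the plasma is a fluid at these temperatures. Simulations, \cite{CLWH}, indicate that this is so up to
$\beta\approx140$. We prove it for $m=2$, the first fractional case.

Write $D_r=\{|z|<r\}$. We denote by $\rho_k$ the correlation functions of a point process with respect to $dA$. The
truncated correlation functions are
$\rho_k^T=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{b\in\pi}\rho_{|b|}((z_i)_{i\in b})$, where $\pi$ runs over the
partitions of $\{1,\dots,k\}$.

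\begin{theorem}\label{T:fluid}
Let $\beta=4$. There is a point process $\Xi$ on $\Cmplx$, with $\rho_1=\frac12$ and with law invariant under all
Euclidean isometries, such that the following hold for some constants $C,c,C_k,c_k>0$.
\begin{itemize}
\item[(i)] For all $n\geq2$ and $r>0$, the restrictions to $D_r$ of $\Xi$ and of the ensemble \eqref{E:law} are within
total variation distance
$$
\exp\bigl\{C\log^2 n-c(\sqrt{2n}-r)\bigr\}.
$$
\item[(ii)] Suppose $|F|,|G|\le1$, that $F$ depends only on the points of $\Xi$ in a disc of radius $r$, and that $G$
depends only on the points at distance at least $d$ from this disc. Then
$$
|\Cov(F,G)|\le C(1+r)^2e^{-cd}.
$$
For discs centred at the origin, the same holds for \eqref{E:law} with any $n$.
\item[(iii)] The truncated correlation functions of $\Xi$ obey
\begin{equation}\label{E:cluster}
|\rho_k^T(z_1,\dots,z_k)|\le C_ke^{-c_k\diam\{z_1,\dots,z_k\}}
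\quad\text{and}\quad \int\rho_2^T(0,z)\,dA(z)=-\rho_1 .
\end{equation}
\end{itemize}
\end{theorem}

By (i), the whole gas apart from a boundary layer of width $O(\log^2n)$ is asymptotically indistinguishable from $\Xi$.
This gives access to macroscopic statistics. For bounded sets of finite perimeter, let
$$
\mathcal L(\Omega,\Omega')=\tfrac12\bigl[\Per(\Omega\cap\Omega')+\Per(\Omega\cup\Omega')
 -\Per(\Omega\setminus\Omega')-\Per(\Omega'\setminus\Omega)\bigr].
$$
This is the length of the common boundary, counted positively where the two sets lie on the same side of it and
negatively where they do not.

\begin{theorem}\label{T:CLT}
Let $\beta=4$ and let $N_n(\Omega)$ be the number of points of \eqref{E:law} in $\Omega$. Fix $t<1$ and sets
$\Omega_1,\dots,\Omega_J\subset D_t$ of finite perimeter. If $R=R_n\to\infty$ with $R\le\sqrt{2n}$, then
$$
R^{-1/2}\bigl[N_n(R\Omega_j)-\tfrac{R^2}{2\pi}|\Omega_j|\bigr],\qquad j\in\{1,\dots,J\},
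$$
converge jointly in law to centred Gaussians with covariance $\sigma^2\mathcal L(\Omega_i,\Omega_j)$, where
\begin{equation}\label{E:sigma}
\sigma^2=-\frac1{\pi^2}\int|z|\,\rho_2^T(0,z)\,dA(z)>0.
\end{equation}
\end{theorem}

This is the planar counterpart of Killip's theorem for the circular ensembles, \cite{Kil}, which extended work of Costin
and Lebowitz, \cite{CL}. There, an independent Gaussian is attached to each end of an arc. Here it is replaced by a white
noise along the boundary curve.

Both theorems come from a spectral estimate. Let $\Fock\subset L^2(dA)$ be the closed span of the orthonormal functions
$$
e_k(z)=z^ke^{-|z|^2/2}/\sqrt{k!},\qquad k\ge0 .
$$
Fix $m\geq2$. Let $\Hil_n$ be the symmetric part of $\Fock^{\otimes n}$ if $m$ is even and the antisymmetric part if $m$
is odd. Let $\Pi_{jk}$ act in the variables $z_j,z_k$ as the orthogonal projection of $L^2(\Cmplx^2)$ onto the closed span of
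$$
e_p\bigl(\tfrac{z_j+z_k}{\sqrt2}\bigr)\,e_\ell\bigl(\tfrac{z_j-z_k}{\sqrt2}\bigr),
\qquad p\ge0,\quad 0\le\ell<m,\quad \ell\equiv m \bmod 2 .
$$
Haldane's Hamiltonian, \cite{Hal}, is $H_n=\sum_{j<k}\Pi_{jk}$ acting on $\Hil_n$. It annihilates $\Psi_n$. The spectral
gap conjecture (see \cite{LS} and the appendix of \cite{Rou}) asserts that for some $\gamma>0$,
\begin{equation}\label{E:gap}
H_n^2\ge\gamma H_n\qquad\text{for all $n$.}
\end{equation}

\begin{theorem}\label{T:gap}
For $m=2$, \eqref{E:gap} holds with $\gamma=9/175$.
\end{theorem}

\begin{theorem}\label{T:general}
Suppose that \eqref{E:gap} holds for some $m\ge2$ and $\gamma>0$. Then Theorems~\ref{T:fluid} and~\ref{T:CLT} hold for
$\beta=2m$, with $\rho_1=\frac1m$, with $\sqrt{mn}$ in place of $\sqrt{2n}$, and with centring $\frac{R^2}{m\pi}|\Omega_j|$.
\end{theorem}

Together, these imply Theorems~\ref{T:fluid} and~\ref{T:CLT}. The method says nothing about $2<\beta<4$, and for
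$\beta=6,8,\dots$ our conclusions are conditional on \eqref{E:gap}.

The closest earlier result is due to Boursier and Lebl\'e, \cite{BL}, who recently proved exponential decay of
correlations and the existence of an infinite-volume limit for $\beta\le2$. We know of no earlier proof of either
property at any $\beta>2$. Results valid at every temperature include Gaussian fluctuations for smooth linear statistics,
\cite{BBNY,LebSer}, translation invariance of subsequential limits, \cite{Leb2}, and upper bounds on the number variance,
\cite{LR,Leb}. The deduction of Gaussian number fluctuations from an \emph{assumed} clustering property goes back to
Martin and Yalcin, \cite{MY}, and Lebowitz, \cite{Lebo}. For $\beta=2$, see \cite{CE}.

For the Laughlin state, the infinite-volume limit and clustering were established on thin cylinders in \cite{JLS}, where
translation invariance is broken. Spectral gaps were proved for truncations of $H_n$ in that geometry in \cite{NWY,WY}.
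We also recall the announcement, \cite{OAI}, of a gap for the fermionic Hamiltonian ($m=3$) on the sphere. We cite it from
memory and use none of its results. However, the idea of bounding $H_n^2$ from below by symmetry-averaged squares, which
appears in Lemma~\ref{L:square}, should be credited there.

That a gap implies clustering is well known for quantum spin systems with a unique ground state, \cite{HK,NS}. In our
setting the particles are bosons in the continuum and $\ker H_n$ is infinite-dimensional. We handle the first difficulty
by following a single colliding pair, in the spirit of Helffer and Sj\"ostrand, \cite{HS}, with exponential weights as
in \cite{CT}. We handle the second by combining rotation invariance with complex conjugation. Chafa\"\i, \cite{Cha}, used
a related device to prove a Poincar\'e inequality at $\beta=2$.

\subsection*{Notation} Positive constants $C$ and $c$, and those implicit in $O(\cdot)$, depend only on $m$ and $\gamma$
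unless we say otherwise. Inner products are conjugate-linear in the first entry, and
$\Cov(F,G)=\Exp\{\bar FG\}-\Exp\{\bar F\}\Exp\{G\}$. We often drop the subscript from $H_n$, $\Psi_n$, $N_n$ and $\Exp_n$.

\section{Background}

\subsection{The lowest Landau level}
The orthogonal projection $Q$ of $L^2(dA)$ onto $\Fock$ has kernel $Q(z,w)=\exp(z\bar w-\frac12|z|^2-\frac12|w|^2)$, whose
modulus is $e^{-|z-w|^2/2}$. We write $Q_j$ when it acts in $z_j$. If $w_1,\dots,w_k$ are obtained from $z_1,\dots,z_k$
by a real orthogonal matrix, then the products $e_{i_1}(w_1)\cdots e_{i_k}(w_k)$ form an orthonormal basis of
$\Fock^{\otimes k}$.

Let $P$ be the orthogonal projection of $L^2(\Cmplx^n)$ onto $\ker H\subset\Hil_n$. Let us say that $\Phi$ has
\emph{degree} $d$ if $\Phi(e^{it}z)=e^{itd}\Phi(z)$. Rotations commute with $Q_j$, $\Pi_{jk}$ and $P$. An element of
$\Hil_n$ of degree $d$ is a homogeneous polynomial times the Gaussian, and it lies in $\ker H$ exactly when $\Delta^m$
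divides this polynomial. So if $d_0=m\binom n2$ and $M=z_1+\dots+z_n$, then
\begin{equation}\label{E:kernel}
\{\Phi\in\ker H:\ \Phi\text{ has degree }d\}=
\begin{cases}\{0\}&: d<d_0\\ \Cmplx\Psi&: d=d_0\\ \Cmplx M\Psi&: d=d_0+1.\end{cases}
\end{equation}

Let $\tau_{jk}$ exchange $z_j$ and $z_k$. For $\Phi\in\Hil_n$ and $k\ge3$ we have
$\Pi_{1k}\Phi=(-1)^m\tau_{2k}\Pi_{12}\Phi$, and likewise with $1$ and $2$ interchanged. Hence, for $\Phi,\Phi'\in\Hil_n$,
\begin{equation}\label{E:pair}
\ip{\Phi'}{H\Phi}=\tbinom n2\ip{\Pi_{12}\Phi'}{\Pi_{12}\Phi},\qquad
\Pi_{12}H\Phi=\Bigl(1+\sum_{k\ge3}W_k+H'\Bigr)\Pi_{12}\Phi,
\end{equation}
where
$$
W_k=(-1)^m\,\Pi_{12}(\tau_{1k}+\tau_{2k})\Pi_{12}\qquad\text{and}\qquad H'=\sum_{3\le j<k}\Pi_{jk}.
$$

The annihilation operator of $u\in\Fock$ is $a(u)\Phi=\sqrt n\int\overline{u(z_1)}\,\Phi\,dA(z_1)$. These operators obey
the canonical commutation relations for even $m$ and the anticommutation relations for odd $m$. We write $a_i=a(e_i)$ and
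$\psi(z)=a(Q(\cdot,z))$. Note that $Q(\cdot,z)$ is a unit vector and that $\psi(z)\Phi=\sqrt n\,\Phi(z,\cdot)$.

Lastly, the magnetic translations $U_\xi f(z)=e^{i\operatorname{Im}(z\bar\xi)}f(z-\xi)$ are unitary on $\Fock$. They obey
the orthogonality relation $\int U_\xi|u\rangle\langle v|U_\xi^*\,dA(\xi)=\ip vu\,1$ in the weak sense; see
\cite[Ch.~1]{Fol}. Applied to all $k$ variables of $\Fock^{\otimes k}$, the translation $U_\xi$ acts as $U_{\sqrt k\xi}$ in
$X=k^{-1/2}\sum z_j$ and trivially in the orthogonal coordinates. Thus for $u,v\in\Fock^{\otimes k}$,
\begin{equation}\label{E:average}
\int U_\xi|u\rangle\langle v|U_\xi^*\,dA(\xi)=\tfrac1k\,1_X\otimes\Tr_X|u\rangle\langle v| ,
\end{equation}
where $\Tr_X$ is the partial trace over the variable $X$.

\subsection{Bounds on the density}

\begin{lemma}\label{L:density}
{\rm(a)} If $0\le V\le1$ on $\Cmplx$, $\epsilon>0$ and $\Phi\in\Hil_n$, then
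$$
\sum_j\ip{\Phi}{V(z_j)\Phi}\le(1+\epsilon^{-1})\,\|\Phi\|^2\!\int V\,dA+\epsilon\ip\Phi{H\Phi}.
$$
{\rm(b)} For $\beta=2m$, the correlation functions of \eqref{E:law} satisfy $\rho_k\le1$. They are Lipschitz in each
variable, with an absolute constant.
\end{lemma}

\begin{proof}
The left side of (a) is $\int V(z)\|\psi(z)\Phi\|^2dA$. For odd $m$ we have $\|\psi(z)\|\le1$ and (a) follows. For even
$m$, the operator $x=\psi(z)^*\psi(z)$ has spectrum in $\{0,1,2,\dots\}$, so $x\le1+\epsilon^{-1}+\epsilon x(x-1)$. Also
$\ip\Phi{x(x-1)\Phi}=\|\psi(z)^2\Phi\|^2$. Only the $\ell=0$ component of $\Phi$ survives on the diagonal $z_1=z_2$, so
$$
\int\|\psi(z)^2\Phi\|^2dA=n(n-1)\int\|\Phi(z,z,\cdot)\|^2dA\le\tbinom n2\|\Pi_{12}\Phi\|^2=\ip\Phi{H\Phi}.
$$
This proves (a).

If $\Phi\in\ker H_n$, then $\psi(z)^2\Phi=0$, and so $\|\psi(z)\Phi\|\le\|\Phi\|$. Moreover $\psi(z)\Phi\in\ker H_{n-1}$.
By iteration, $\rho_k=\|\psi(z_1)\cdots\psi(z_k)\Psi\|^2\le1$. As a function of one variable,
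$\rho_k=\|f(z)\|^2e^{-|z|^2}$ with $f$ entire and vector-valued. The entire function
$u\mapsto f(z+u)e^{-\bar zu-|z|^2/2}$ has squared norm $\rho_k(z+u)e^{|u|^2}\le e^{|u|^2}$. Cauchy's estimate at $u=0$ now
bounds the gradient of $\rho_k$.
\end{proof}

\subsection{A central limit theorem}
The following is a version of the argument of \cite{Lebo,MY}. It reduces Theorem~\ref{T:CLT} to Theorem~\ref{T:fluid}.

\begin{prop}\label{P:CLT}
Consider an isometry-invariant point process with $\rho_1>0$ that obeys \eqref{E:cluster}, and bounded sets
$\Omega_1,\dots,\Omega_J$ of finite perimeter. As $R\to\infty$, the variables
$R^{-1/2}[N(R\Omega_j)-\Exp N(R\Omega_j)]$ converge jointly in law to centred Gaussians with covariance
$\sigma^2\mathcal L(\Omega_i,\Omega_j)$, and \eqref{E:sigma} holds.
\end{prop}

\begin{proof}
Let $\delta_\Omega(x,y)=1_{R\Omega}(x)-1_{R\Omega}(y)$. By the sum rule in \eqref{E:cluster},
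$$
\Cov\bigl(N(R\Omega),N(R\Omega')\bigr)=-\tfrac12\iint\delta_\Omega\,\delta_{\Omega'}\,\rho_2^T(x,y)\,dA(x)\,dA(y).
$$
For a unit vector $e$, the ratio $s^{-1}|\Omega\triangle(\Omega+se)|$ is at most $\Per(\Omega)$. As $s\downarrow0$ it has a
limit, whose average over $e$ is $\frac2\pi\Per(\Omega)$; see \cite{Gal}. By dominated convergence,
$R^{-1}\Var N(R\Omega)\to\sigma^2\Per(\Omega)$. The limiting covariances then follow from the identity
$$
2\delta_\Omega\delta_{\Omega'}=\delta_{\Omega\cap\Omega'}^2+\delta_{\Omega\cup\Omega'}^2
-\delta_{\Omega\setminus\Omega'}^2-\delta_{\Omega'\setminus\Omega}^2 .
$$

The spectral density of the process is a positive multiple of
$$
S(\xi)=\rho_1+\int\cos(\xi\cdot z)\rho_2^T(0,z)\,dA=-\int[1-\cos(\xi\cdot z)]\rho_2^T(0,z)\,dA .
$$
Thus $S\geq0$, and $S\to\rho_1$ at infinity. Since $\int[1-\cos(\xi\cdot z)]|\xi|^{-3}d^2\xi=2\pi|z|$, we obtain
$2\pi^3\sigma^2=\int S(\xi)|\xi|^{-3}d^2\xi>0$.

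Let $f$ be a fixed real linear combination of the functions $1_{R\Omega_j}$. The $k$th cumulant of $\sum_i f(z_i)$ is
$\sum_\pi\int\rho^T_{|\pi|}\prod_{b\in\pi}f(z_b)^{|b|}dA(z_b)$, which is at most a constant times $R^2$ by
\eqref{E:cluster}. After normalization, all cumulants of order $k\ge5$ therefore tend to zero. A theorem of Janson,
\cite[Theorem~1]{Jan}, states that if the first two cumulants converge and all those of sufficiently high order tend to
zero, then the variables converge in law to the corresponding Gaussian. The Cram\'er--Wold device completes the proof.
\end{proof}

\section{The spectral gap}

This section proves Theorem~\ref{T:gap}, so $m=2$. As $H_2$ is a projection, we may take $n\ge3$. As $H$ is bounded, it
suffices to test \eqref{E:gap} on a symmetric polynomial times the Gaussian. Let $\Phi$ be such a function and let
$g=\Pi_{12}\Phi$. If $g=0$ there is nothing to prove, so we normalize $\|g\|=1$. Then $\ip\Phi{H\Phi}=\binom n2$.

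We use the coordinates
\begin{equation}\label{E:coord}
w=\tfrac{z_1+z_2}{\sqrt2},\qquad \zeta=\tfrac{z_1-z_2}{\sqrt2},\qquad
X=\tfrac{z_1+z_2+z_3}{\sqrt3},\qquad Y=\tfrac{z_1+z_2-2z_3}{\sqrt6}.
\end{equation}
Both $(w,\zeta,z_3)$ and $(X,\zeta,Y)$ are orthogonal systems. Expand
$$
g=e_0(\zeta)\sum_\ell e_\ell(Y)\,g_\ell(X,z_4,\dots,z_n),
$$
which is a finite sum, and set
$$
\nu_\ell=(n-2)\|g_\ell\|^2\geq0,\qquad \eta=\ip g{H'g}\ge0 .
$$
Thus $\nu_\ell$ counts the particles with angular momentum $\ell$ about the colliding pair. No non-zero linear function of
$(\zeta,Y)$ is symmetric in $z_1,z_2,z_3$. Hence $\Phi$ has no component of degree one in $(\zeta,Y)$, and so
\begin{equation}\label{E:nu1}
\nu_1=0.
\end{equation}

The transposition $\tau_{23}$ fixes $X$ and preserves the total degree in $(\zeta,Y)$. Let $x_{j\ell}$ be its diagonal
matrix element at $e_j(\zeta)e_\ell(Y)$, and define
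$$
h_j=1+\sum_\ell x_{j\ell}\,\nu_\ell,\qquad j\ge0 .
$$
The next two lemmas give linear constraints on the numbers $\nu_\ell$ and $\eta$. The theorem is a linear combination of
these constraints.

\begin{lemma}\label{L:holes}
We have $h_j\ge0$ for every $j\geq0$, and
\begin{equation}\label{E:ratio}
\ip\Phi{H^2\Phi}=(2h_0-1+\eta)\ip\Phi{H\Phi}.
\end{equation}
\end{lemma}

\begin{proof}
Let $g^{(j)}$ be the unit vector obtained from $g$ by replacing $e_0(\zeta)$ with $e_j(\zeta)$. Since $\tau_{23}$ preserves
degree, $h_j=1+(n-2)\ip{g^{(j)}}{\tau_{23}g^{(j)}}$. Now $g^{(j)}$ is symmetric in $z_3,\dots,z_n$. If $\mathcal S$ is the
orthogonal projection onto functions symmetric in $z_2,\dots,z_n$, then
$$
h_j=\Bigl\langle g^{(j)},\Bigl(1+\sum_{k\ge3}\tau_{2k}\Bigr)g^{(j)}\Bigr\rangle
=(n-1)\ip{g^{(j)}}{\mathcal Sg^{(j)}}\ge0 .
$$
By \eqref{E:pair} and $\tau_{12}g=g$, we have
$\ip\Phi{H^2\Phi}=\binom n2[1+2(n-2)\ip g{\tau_{23}g}+\eta]$. This is \eqref{E:ratio}.
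\end{proof}

\begin{lemma}\label{L:square}
We have $9\nu_3+2\nu_4\le24\nu_0+\frac{81}2(1+3\eta)$.
\end{lemma}

\begin{proof}
Let $u_p=e_p(w)e_0(\zeta)$. For any $k$, define $B_p:\Hil_k\to\Hil_{k-2}$ by
$$
B_p\phi=\tbinom k2^{1/2}\iint\overline{u_p}\,\phi\,dA(z_1)\,dA(z_2).
$$
In particular, $B_0=a_0^2/\sqrt2$ and $B_1=a_0a_1$. The commutation relations give
\begin{gather*}
(1-a_0^*a_0)^2=1-a_0^*a_0+2B_0^*B_0,\qquad (1-a_0^*a_0)a_1^*a_0=a_1^*a_0-\sqrt2B_1^*B_0,\\
a_0^*a_1a_1^*a_0=a_0^*a_0+B_1^*B_1 .
\end{gather*}
Therefore, for any $\phi\in\Hil_n$,
\begin{align}
0&\le\bigl\|(1-a_0^*a_0)B_3\phi+\sqrt2\,a_1^*a_0B_4\phi\bigr\|^2\notag\\
&=\|B_3\phi\|^2\label{E:two}\\
&\quad-\|a_0B_3\phi\|^2+2\sqrt2\operatorname{Re}\ip{a_1B_3\phi}{a_0B_4\phi}+2\|a_0B_4\phi\|^2\label{E:three}\\
&\quad+2\|B_0B_3\phi\|^2-4\operatorname{Re}\ip{B_1B_3\phi}{B_0B_4\phi}+2\|B_1B_4\phi\|^2 .\label{E:four}
\end{align}
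We take $\phi=U_\xi^*\Phi$, integrate against $dA(\xi)$, and divide by $\binom n2$. The three lines are then evaluated by
\eqref{E:average} with $k=2,3,4$, respectively.

Line \eqref{E:two} contributes $\frac12$.

For \eqref{E:three}, write $e_p(w)e_i(z_3)=\sum_\ell c_\ell^{p,i}e_{p+i-\ell}(X)e_\ell(Y)$. When $p+i=p'+i'$, the term
$\ip{a_iB_p\phi}{a_{i'}B_{p'}\phi}$ contributes $\frac13\sum_\ell c_\ell^{p,i}c_\ell^{p',i'}\nu_\ell$. By \eqref{A:three},
the whole line contributes
$$
\tfrac1{81}(24\nu_0+20\nu_1-6\nu_2-9\nu_3-2\nu_4).
$$

Line \eqref{E:four} vanishes if $n=3$. In general it is at most
$$
2\|B_0B_3\phi\|^2+\|(B_1B_3-B_0B_4)\phi\|^2+2\|B_1B_4\phi\|^2 .
$$
Each of these three terms is $\binom n2\binom{n-2}2$ times the expectation in $\phi$ of $|u\rangle\langle u|$, where
$u\in\Fock^{\otimes4}$ lies in the range of $\Pi_{12}\Pi_{34}$ and $\|u\|^2=2$. The partial trace of $|u\rangle\langle u|$
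is positive with trace $2$. So by \eqref{E:average}, the average of $|u\rangle\langle u|$ is at most
$\frac24\Pi_{12}\Pi_{34}$. Since $\eta=\binom{n-2}2\|\Pi_{34}g\|^2$, the line contributes at most $\frac32\eta$.

Adding these contributions and using \eqref{E:nu1} and $\nu_2\ge0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gap}]
Consider the polynomial
\begin{equation}\label{E:q}
\begin{aligned}
q(j)&=\tfrac18(j-1)(j-7)(j-8)(3j+50)\\
&=-350+350\tbinom j1-140\tbinom j2+15\tbinom j3+9\tbinom j4 .
\end{aligned}
\end{equation}
It is non-negative at every integer $j\ge1$. By Lemma~\ref{L:holes} and the summation formula \eqref{A:sum},
$$
-350h_0\le\sum_{j\ge0}2^{-j}q(j)h_j
=-232+\tfrac8{27}\bigl(-1117\nu_0+789\nu_1-238\nu_2+36\nu_3+8\nu_4\bigr).
$$
Lemma~\ref{L:square} gives $36\nu_3+8\nu_4\le96\nu_0+162(1+3\eta)$. In view of \eqref{E:nu1}, the right side is at most
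$-232+48(1+3\eta)$. Thus $350h_0\ge184-144\eta$, and so
$$
2h_0-1+\eta\ge\frac{9+31\eta}{175}\ge\frac9{175}.
$$
The theorem now follows from \eqref{E:ratio}.
\end{proof}

\section{Decay of correlations}

In this section and the next, $m\ge2$ is arbitrary, $\beta=2m$, and \eqref{E:gap} is assumed. We begin by showing that
$1-P$ is a local operator.

Call an integral operator $\mathcal K$ on $L^2(\Cmplx^k)$, $k\le3$, \emph{tight} if its kernel at $(x,y)$ is bounded by
$Ce^{-c\diam(x,y)^2}$, where the diameter is that of the $2k$ coordinates. The row and column integrals of such a kernel
at $x$ are at most $Ce^{-c\diam(x)^2}$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{E:tight}
|\ip f{\mathcal Kf}|+\|\mathcal Kf\|^2\le C\int e^{-c\diam(x)^2}|f(x)|^2 .
\end{equation}
The explicit kernels show that $Q$ and $\Pi_{12}$ are tight. So is $W_3$, because $\Pi_{12}\tau_{23}\Pi_{12}$ has kernel
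$$
\int\Pi_{12}(z_1,z_2;y,z_3')\,\Pi_{12}(y,z_3;z_1',z_2')\,dA(y),
$$
and similarly for $\tau_{13}$. If $\omega:\Cmplx\to\Reals$ is $1$-Lipschitz, then conjugation by $e^{\omega(z_1)}$ preserves
tightness, with constants that do not depend on $\omega$. For such $\omega$ we define
$$
\|\Phi\|_\omega^2=n\bigl\|e^{\omega(z_1)}(1-Q_1)\Phi\bigr\|^2+\tbinom n2\bigl\|e^{\omega(z_1)}\Pi_{12}\Phi\bigr\|^2 .
$$

\begin{prop}\label{P:local}
There is $\theta\in(0,1)$, depending only on $m$ and $\gamma$, with the following property. If $\omega\ge0$ is
$1$-Lipschitz and $\Phi,\Phi'\in L^2(\Cmplx^n)$ have the same permutation symmetry as $\Psi$, then
$$
|\ip\Phi{(1-P)\Phi'}|\le C\|\Phi\|_\omega\|\Phi'\|_{-\theta\omega}.
$$
\end{prop}

\begin{proof}
Let $\mathbf Q=Q_1\cdots Q_n$ and split $1-P=(1-\mathbf Q)+(\mathbf Q-P)$. As the $Q_j$ are commuting projections,
$1-\mathbf Q=\sum_j(1-Q_j)T_j$, where $T_j=[1+\sum_{k\ne j}(1-Q_k)]^{-1}$. By symmetry,
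$$
\ip\Phi{(1-\mathbf Q)\Phi'}=n\ip{(1-Q_1)\Phi}{T_1(1-Q_1)\Phi'}.
$$
Since $T_1$ is a contraction that commutes with functions of $z_1$, this is bounded in modulus by
$\|\Phi\|_{\theta\omega}\|\Phi'\|_{-\theta\omega}$.

For the second part, let $g_t=\Pi_{12}e^{-tH}\mathbf Q\Phi$. From $\mathbf Q-P=\int_0^\infty He^{-tH}\mathbf Q\,dt$ and
\eqref{E:pair},
\begin{equation}\label{E:heat}
\ip\Phi{(\mathbf Q-P)\Phi'}=\tbinom n2\int_0^\infty\ip{g_t}{\Pi_{12}\Phi'}\,dt .
\end{equation}
We estimate $g_t$ in two ways. First, $\binom n2\|g_t\|^2=\ip{\mathbf Q\Phi}{He^{-2tH}\mathbf Q\Phi}$, so \eqref{E:gap}
yields $\|g_t\|\le e^{-\gamma t}\|g_0\|$.

Second, suppose for the moment that $\omega$ is bounded and put $f=e^{\omega(z_1)}g_t$. The weight commutes with $H'$, so
\eqref{E:pair} and \eqref{E:tight} give
$$
\tfrac12\tfrac d{dt}\|f\|^2\le-\ip f{H'f}+C\sum_{k\ge3}\ip f{e^{-c|z_1-z_k|^2}f}.
$$
For fixed $z_1,z_2$, the function $f$ belongs to $\Hil_{n-2}$. By Lemma~\ref{L:density}(a) with $\epsilon=1/C$, the right
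side is at most $K\|f\|^2$, where $K$ depends only on $m$. Thus $\|e^\omega g_t\|\le e^{Kt}\|e^\omega g_0\|$. Monotone
convergence extends this to unbounded $\omega$.

Now take $\theta=\gamma/(2K+2\gamma)$. By H\"older's inequality and $\omega\ge0$,
$$
\|e^{\theta\omega}g_t\|\le\|e^\omega g_t\|^\theta\|g_t\|^{1-\theta}\le e^{-\gamma t/2}\|e^\omega g_0\|
\le e^{-\gamma t/2}\|e^\omega\Pi_{12}\Phi\|.
$$
The last step uses $g_0=Q_3\cdots Q_n\Pi_{12}\Phi$. Inserting this in \eqref{E:heat} completes the proof.
\end{proof}

\begin{definition}
Let $\alpha\geq0$ be a function on $\Cmplx$ of at most polynomial growth. A measurable function $F$ of finite
configurations has \emph{influence} $\alpha$ if $|F(Z\cup\{z\})-F(Z)|\le\alpha(z)$ for all $Z$ and $z$. We write
$\mathcal A_r$ for the class of functions with influence $2\cdot1_{D_r}$.
\end{definition}

This class contains every $F$ with $|F|\le1$ that depends only on the points in $D_r$. It also contains $\sum f(z_j)$
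whenever $|f|\le1_{D_r}$.

\begin{lemma}\label{L:influence}
If $F$ has influence $\alpha$ and $\omega$ is $1$-Lipschitz, then $\|F\Psi\|_\omega\le C\|e^\omega\alpha\|_{L^2(dA)}$.
\end{lemma}

\begin{proof}
The operator $1-Q_1$ annihilates $F(z_2,\dots,z_n)\Psi$, and $\Pi_{12}$ annihilates $F(z_3,\dots,z_n)\Psi$. We subtract
these from $F\Psi$ and apply \eqref{E:tight} to get
\begin{align*}
\|F\Psi\|_\omega^2&\le C\int e^{2\omega}\alpha^2\rho_1\,dA\\
&\quad+C\iint e^{2\omega(z)-c|z-z'|^2}[\alpha(z)+\alpha(z')]^2\rho_2(z,z')\,dA(z)\,dA(z').
\end{align*}
The result follows since $\rho_1,\rho_2\le1$.
\end{proof}

From now on we use the weight $\omega_r(z)=(|z|-r)_+$ and write
$$
[\alpha]_r=\|e^{-\theta\omega_r}\alpha\|_{L^2(dA)}.
$$

\begin{prop}\label{P:decay}
If $F\in\mathcal A_r$ and $G$ has influence $\alpha$, then under \eqref{E:law},
$$
|\ip{F\Psi}{(1-P)G\Psi}|+|\Cov(F,G)|\le Cr\,[\alpha]_r .
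$$
\end{prop}

\begin{proof}
The first term is covered by Proposition~\ref{P:local} and Lemma~\ref{L:influence}. For the second, split $G=G_-+G_+$ in
$L^2(|\Psi|^2)$, where $G_-$ collects the components of degree $\le0$ and $G_+$ those of degree $>0$. Conjugation reverses
the degree, so \eqref{E:kernel} gives $P(G_-\Psi)=\Exp\{G\}\Psi$ and $P(\overline{G_+}\Psi)=0$. Hence
$$
\Cov(F,G)=\ip{F\Psi}{(1-P)G_-\Psi}+\overline{\ip{\bar F\Psi}{(1-P)\overline{G_+}\Psi}} .
$$
The vectors $G_-\Psi$ and $\overline{G_+}\Psi$ are obtained from $G\Psi$ and $\bar G\Psi$ by spectral projections of the
rotation group. As $\omega_r$ is radial, these projections do not increase $\|\cdot\|_{-\theta\omega_r}$. Moreover,
$\bar F$ and $\bar G$ have the same influences as $F$ and $G$. So Proposition~\ref{P:local} and Lemma~\ref{L:influence}
bound both terms.
\end{proof}

Taking $\alpha=2\cdot1_{\{|z|\ge r+d\}}$ gives $[\alpha]_r^2\le C(1+r+d)e^{-2\theta d}$. This proves
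Theorem~\ref{T:fluid}(ii) for finite $n$ and discs centred at the origin.

\section{The bulk limit}

We first show that small translations have almost no effect on the bulk. We then compare $n$ with $n-1$ by removing a
particle from the outermost orbital. Throughout, $n$ is large, and
$$
k=m(n-1),\qquad L=10\,\theta^{-1}\log n .
$$

The polynomial $\Delta^m$ is homogeneous and has degree $k$ in each variable. So $\rho_1$ is a combination of
$|e_0|^2,\dots,|e_k|^2$ with non-negative coefficients that sum to $n$. As $\int e^{|z|^2/2}|e_i|^2dA=2^{i+1}$, it follows that
\begin{equation}\label{E:tail}
\int_{|z|^2>4mn}|z|^2\rho_1\,dA\to0\qquad\text{as }n\to\infty.
\end{equation}
Define $r_n$ by $\int_{|z|>r_n}\rho_1\,dA=1$. By \eqref{E:tail} and $\rho_1\le1$, we have $n-1\le r_n^2\le4mn$.

Since $\Delta$ is translation invariant, integration by parts gives
\begin{equation}\label{E:parts}
\Exp\{\bar MG\}=\Exp\Bigl\{\sum_j\partial G/\partial z_j\Bigr\}
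\end{equation}
for Lipschitz $G$. In particular, $\Exp|M|^2=n$.

\begin{lemma}\label{L:shift}
If $F\in\mathcal A_r$ with $r\le r_n$, then $|\Exp\{\bar FM\}|\le Cn^2e^{-\theta(r_n-r)}$.
\end{lemma}

\begin{proof}
Let $G=\sum v(z_j)$, where $v(z)=(z-r_n^2/\bar z)1_{\{|z|>r_n\}}$. The function $v$ is Lipschitz, with
$\partial v/\partial z=1_{\{|z|>r_n\}}$. So $\Exp\{\bar MG\}=1$ by \eqref{E:parts}. Since $G$ has degree one, $\Exp G=0$
and \eqref{E:kernel} gives $P(G\Psi)=n^{-1}M\Psi$. Thus
$$
n^{-1}\Exp\{\bar FM\}=\Cov(F,G)-\ip{F\Psi}{(1-P)G\Psi}.
$$
Now apply Proposition~\ref{P:decay} with $\alpha=2(|z|-r_n)_+$, for which $[\alpha]_r^2\le Cr_ne^{-2\theta(r_n-r)}$.
\end{proof}

\begin{lemma}\label{L:flat}
Let $r=r_n-L$ and let $\bar\rho$ be the average of $\rho_1$ over $D_r$. Then
\begin{equation}\label{E:flat}
\int_{D_r}|\rho_1-\bar\rho|\,dA=O(n^{-7}),\qquad \bar\rho=\tfrac1m+O(L^2/n).
\end{equation}
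Moreover, $\Lambda=\sum_j\log\max(|z_j|^2,L^2)$ satisfies $\Exp\Lambda\le n\log(mn)-n+CL^2$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:shift} and \eqref{E:parts} to $\sum f(z_j)$, with $f\in C_c^1(D_r)$ real and $|f|\le1$. This gives
$\int_{D_r}|\nabla\rho_1|=O(n^{-8})$. The $L^1$ Poincar\'e inequality on $D_r$ then yields the first half of \eqref{E:flat}.

Regard $\rho_1$ as a function of $s=|z|^2$, so that $dA$ becomes $ds$, and write $s_n=r_n^2$. By scaling,
$\int s\rho_1\,ds=n+m\binom n2$. Now compute $\int\rho_1\,ds$ and $\int(s_n-s)\rho_1\,ds$ by splitting at $r^2$ and $s_n$.
The middle interval has length $O(L\sqrt n)$ and $\rho_1\le1$ there. The last interval has mass one and is controlled by
\eqref{E:tail}. The outcome is
$$
n=\bar\rho s_n+O(L\sqrt n),\qquad ns_n-\tfrac m2n^2=\tfrac12\bar\rho s_n^2+O(L^2n).
$$
Inserting the first relation in the second gives $s_n=mn+O(L\sqrt n)$. The second may then be rewritten as
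$$
\tfrac12\bigl(\tfrac1m-\bar\rho\bigr)s_n^2=\tfrac1{2m}(s_n-mn)^2+O(L^2n)=O(L^2n),
$$
which completes the proof of \eqref{E:flat}.

Let $\varphi(s)=\log\frac s{mn}-\frac s{mn}+1$. This function is non-positive, vanishes to second order at $mn$, and has
$\int_0^{mn}\varphi=-mn/2$ and $\int_0^{r^2}\varphi^2=O(n)$. So by \eqref{E:flat} and the Cauchy--Schwarz inequality,
$$
\int_0^\infty\varphi\rho_1\,ds\le\bar\rho\int_0^{r^2}\varphi\,ds+O(1)=-\tfrac n2+O(L^2).
$$
With the known values of $\int\rho_1$ and $\int s\rho_1$, this says $\int\rho_1\log s\,ds\le n\log(mn)-n+CL^2$. Replacing
$s$ by $\max(s,L^2)$ adds at most $\int_0^{L^2}\log(L^2/s)\,ds=L^2$.
\end{proof}

Let $\pi_j$ be the projection onto $e_k$ in the variable $z_j$. The coefficient of $z_1^k$ in $\Delta^m$ is
$\Delta(z_2,\dots,z_n)^m$. Therefore
\begin{equation}\label{E:top}
\pi_1\Psi_n=\sqrt{\lambda/n}\;e_k(z_1)\Psi_{n-1}(z_2,\dots,z_n),\qquad\text{where}\quad\lambda=n\,k!\,Z_{n-1}/Z_n .
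\end{equation}

\begin{lemma}\label{L:top}
We have $\lambda\ge\exp(-C\log^2n)$.
\end{lemma}

\begin{proof}
The disc $D_{1/n}$ has $dA$-measure $n^{-2}$, and so
$$
\frac{Z_{n-1}}{n^2Z_n}=\Exp\Bigl\{1_{D_{1/n}}(z_1)\,e^{|z_1|^2}\prod_{j\ge2}|z_1-z_j|^{-2m}\Bigr\}.
$$
When $|z_1|<1/n$, we have $|z_1-z_j|\le(1+\frac1n)\max(|z_j|,L)$. Setting $F=N(D_{1/n})$, we deduce that
$\lambda\ge c\,k!\,n^2\Exp\{Fe^{-m\Lambda}\}$.

By \eqref{E:flat}, $\Exp F\ge cn^{-2}$. Up to an additive constant, $\Lambda$ is the linear statistic of
$2\log_+(|z|/L)$. So Proposition~\ref{P:decay} with $r=1$ gives $\Cov(F,\Lambda)=O(n^{-10})$. By Jensen's inequality with
weight $F$,
$$
\Exp\{Fe^{-m\Lambda}\}\ge\Exp\{F\}\exp\bigl(-m\Exp\{F\Lambda\}/\Exp\{F\}\bigr)\ge cn^{-2}e^{-m\Exp\Lambda}.
$$
The claim follows from Lemma~\ref{L:flat}, because $\log k!=mn\log(mn)-mn+O(\log n)$.
\end{proof}

\begin{lemma}\label{L:step}
Suppose $F$ is real, $|F|\le1$, and $F$ depends only on the points in $D_r$, where $r\le\sqrt{mn}$. Then
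$$
|\Exp_nF-\Exp_{n-1}F|\le\exp\bigl\{C\log^2n-\theta(\sqrt{mn}-r)\bigr\}.
$$
\end{lemma}

\begin{proof}
We evaluate $\ip{F\Psi}{\Phi'}$ in two ways, where $\Phi'=\sum_j\pi_j\Psi\in\Hil_n$. This vector has the same degree as
$\Psi$, so $P\Phi'=\lambda\Psi$ by \eqref{E:kernel} and \eqref{E:top}. As $\Pi_{12}\Psi=0$, we also have
$\Pi_{12}\Phi'=2\Pi_{12}\pi_1\Psi$. Using \eqref{E:top}, \eqref{E:tight}, and the bound $\rho_1\le1$ for $n-1$ particles, we
find $\|\Phi'\|_{-\theta\omega_r}\le C\sqrt\lambda\,[e_k]_r$. Hence Proposition~\ref{P:local} and Lemma~\ref{L:influence} give
$$
|\ip{F\Psi}{\Phi'}-\lambda\Exp_nF|\le Cr\sqrt\lambda\,[e_k]_r .
$$

On the other hand, $\ip{F\Psi}{\Phi'}=n\ip{F\Psi}{\pi_1\Psi}$. The function $F'=F(z_2,\dots,z_n)$ commutes with $\pi_1$, so
$n\ip{F'\Psi}{\pi_1\Psi}=\lambda\Exp_{n-1}F$. Since $|F-F'|\le2\cdot1_{D_r}(z_1)$,
$$
|\ip{F\Psi}{\Phi'}-\lambda\Exp_{n-1}F|\le2n\,\|1_{D_r}(z_1)\Psi\|\,\|1_{D_r}(z_1)\pi_1\Psi\|\le2r\sqrt\lambda\,[e_k]_r .
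$$
Thus $|\Exp_nF-\Exp_{n-1}F|\le Cr\lambda^{-1/2}[e_k]_r$.

Under $|e_k|^2dA$, the radius $t=|z|$ has density $2t^{2k+1}e^{-t^2}/k!$. Its logarithm has second derivative at most $-2$.
Its maximum, at $t_0=(k+\frac12)^{1/2}$, is bounded by Stirling's formula. So the density is at most $Ce^{-(t-t_0)^2}$, and
$[e_k]_r\le Ce^{-\theta(\sqrt{mn}-r)}$. Lemma~\ref{L:top} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:general}]
Sum the bound of Lemma~\ref{L:step} over all sizes $n'>n$, treating $n'\le4n$ and $n'>4n$ separately. The result is a
bound of the same form with a larger $C$. So the restrictions of \eqref{E:law} to each $D_r$ converge in total variation.
The limits are consistent and define a point process $\Xi$ that obeys (i). When $r>\sqrt{mn}$, or $n$ is bounded, (i) is
trivial after enlarging $C$.

The law of $\Xi$ inherits invariance under rotations and reflections. Let $F$ be real, bounded, and dependent only on the
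points in a bounded set. Then
$$
u_n(\xi):=\Exp_nF(Z+\xi)=\Exp_n\bigl\{F(Z)\exp\bigl(2\operatorname{Re}(\bar\xi M)-n|\xi|^2\bigr)\bigr\}.
$$
Applying this formula to translates of $F$ shows that $|\nabla u_n(\xi)|=2|\Exp_n\{F(Z+\xi)M\}|$. By Lemma~\ref{L:shift},
this tends to zero locally uniformly in $\xi$. Thus $\Xi$ is translation invariant.

We have already proved (ii) for finite $n$. It passes to $\Xi$ when $G$ depends on a bounded region, then to all $G$ by
martingale convergence, and then to all discs by translation invariance.

By Lemma~\ref{L:density}(b), the number of points in a bounded set has moments bounded uniformly in $n$. Hence the
factorial moment measures converge. Being uniformly Lipschitz, the correlation functions converge locally uniformly to
those of $\Xi$. In particular, $\rho_1=\frac1m$ by \eqref{E:flat}.

We turn to (iii). Consider $x_1,\dots,x_p\in\overline{D_r}$ and $y_1,\dots,y_{p'}\notin D_{r+d}$. We claim that for $\Xi$,
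and for every $n$,
\begin{equation}\label{E:factor}
|\rho_{p+p'}(x,y)-\rho_p(x)\rho_{p'}(y)|\le C(1+r)^2e^{-cd},
\end{equation}
where constants may now depend on $p$ and $p'$. We may assume $d$ is large. Let $\delta$ be small. After moving the points
by $O(\delta)$, which changes the left side by $O(\delta)$, the discs of radius $\delta$ about them are disjoint. Let $F$ and
$G$ be the indicators that all discs about the $x_i$, respectively the $y_i$, are occupied. Lemma~\ref{L:density}(b) gives
$\Exp F=\delta^{2p}[\rho_p(x)+O(\delta)]$, and similarly for $G$ and $FG$. By (ii), the left side of \eqref{E:factor} is at
most $C\delta+C\delta^{-2p-2p'}(1+r)^2e^{-cd}$. Choosing $\delta=e^{-c'd}$ with $c'$ small proves the claim.

Now take $p\geq2$ points of diameter $D$. There is an annulus centred at one of them, with inner radius at most $D$ and
width $D/p$, that separates them into two non-empty groups. The function $\rho_p^T$ is a polynomial in the bounded
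correlation functions of subsets of the points, and it vanishes when these all factor across the two groups. So
\eqref{E:factor} and translation invariance give the first part of \eqref{E:cluster}. For finite $n$, we have
$\int\rho_2^T(0,z)\,dA=-\rho_1(0)$ exactly, while \eqref{E:factor} gives $|\rho_2^T(0,z)|\le Ce^{-c|z|}$ uniformly in $n$.
Dominated convergence yields the second part. This proves all of Theorem~\ref{T:fluid} for $\beta=2m$.

Finally, the sets $R\Omega_j$ in Theorem~\ref{T:CLT} lie in $D_{t\sqrt{mn}}$. By (i) we may replace the finite ensemble by
$\Xi$, to which Proposition~\ref{P:CLT} applies.
\end{proof}

\appendix
\section{Some matrix elements}

We collect the elementary computations used in Section~3, in the coordinates \eqref{E:coord}.

The transposition $\tau_{23}$ sends $\zeta$ to $\frac12(\zeta+\sqrt3Y)$ and $Y$ to $\frac12(\sqrt3\zeta-Y)$. The number
$x_{j\ell}$ is the coefficient of $\zeta^jY^\ell$ in the image of this monomial:
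$$
x_{j\ell}=(-1)^\ell2^{-j-\ell}\sum_i\binom ji\binom\ell i(-3)^i,\qquad\text{so}\qquad
\sum_{j\ge0}x_{j\ell}\,y^j=\frac2{2-y}\Bigl(\frac{2y-1}{2-y}\Bigr)^\ell
$$
for $|y|<2$. At $y=(1+t)/2$, the right side is $\frac4{3-t}\bigl(\frac{2t}{3-t}\bigr)^\ell$. Extracting the coefficient of
$t^i$ and using $\sum_j2^{-j}\binom ji=2$, we find
\begin{equation}\label{A:sum}
\sum_{j\ge0}2^{-j}\binom ji h_j=2+\frac43\,3^{-i}\sum_{\ell=0}^i\binom i\ell2^\ell\nu_\ell .
\end{equation}
The coefficients $(q_0,\dots,q_4)=(-350,350,-140,15,9)$ in \eqref{E:q} have sum $-116$, and
$$
9\sum_i3^{-i}\binom i\ell q_i=-2234,\ 789,\ -119,\ 9,\ 1\qquad\text{for }\ell=0,1,2,3,4 .
$$
This gives the identity used in the proof of Theorem~\ref{T:gap}.

Next, $w=(\sqrt2X+Y)/\sqrt3$ and $z_3=(X-\sqrt2Y)/\sqrt3$. By the binomial theorem, the coefficients in
Lemma~\ref{L:square} satisfy
$$
(c_\ell^{p,0})^2=\binom p\ell\frac{2^{p-\ell}}{3^p},\qquad c_\ell^{3,1}=\frac{4-3\ell}{2\sqrt2}\,c_\ell^{4,0}.
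$$
Consequently,
\begin{equation}\label{A:three}
-(c_\ell^{3,0})^2+2\sqrt2\,c_\ell^{3,1}c_\ell^{4,0}+2(c_\ell^{4,0})^2
=\tfrac{24}{27},\ \tfrac{20}{27},\ -\tfrac6{27},\ -\tfrac9{27},\ -\tfrac2{27}
\end{equation}
for $\ell=0,1,2,3,4$, and this quantity vanishes for $\ell>4$.

\begin{thebibliography}{99}

\bibitem{BBNY} R.~Bauerschmidt, P.~Bourgade, M.~Nikula, and H.-T.~Yau,
The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem.
\textit{Adv. Theor. Math. Phys.} \textbf{23} (2019), 841--1002.

\bibitem{BL} J.~Boursier and T.~Lebl\'e,
Existence of a fluid phase for the two-dimensional one-component plasma. Preprint \texttt{arXiv:2611.17174}.

\bibitem{CLWH} J.~M.~Caillol, D.~Levesque, J.~J.~Weis, and J.~P.~Hansen,
A Monte Carlo study of the classical two-dimensional one-component plasma.
\textit{J. Stat. Phys.} \textbf{28} (1982), 325--349.

\bibitem{Cha} D.~Chafa\"\i,
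An optimal Poincar\'e inequality for the complex Ginibre log-gas. Preprint \texttt{arXiv:2608.19358}.

\bibitem{CE} L.~Charles and B.~Estienne,
Entanglement entropy and Berezin--Toeplitz operators. \textit{Comm. Math. Phys.} \textbf{376} (2020), 521--554.

\bibitem{CT} J.~M.~Combes and L.~Thomas,
Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators.
\textit{Comm. Math. Phys.} \textbf{34} (1973), 251--270.

\bibitem{CL} O.~Costin and J.~L.~Lebowitz,
Gaussian fluctuation in random matrices. \textit{Phys. Rev. Lett.} \textbf{75} (1995), 69--72.

\bibitem{Fol} G.~B.~Folland, \textit{Harmonic analysis in phase space.} Princeton University Press, 1989.

\bibitem{Gal} B.~Galerne,
Computation of the perimeter of measurable sets via their covariogram. Applications to random sets.
\textit{Image Anal. Stereol.} \textbf{30} (2011), 39--51.

\bibitem{Gin} J.~Ginibre,
Statistical ensembles of complex, quaternion, and real matrices. \textit{J. Math. Phys.} \textbf{6} (1965), 440--449.

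\bibitem{Hal} F.~D.~M.~Haldane,
Fractional quantization of the Hall effect: a hierarchy of incompressible quantum fluid states.
\textit{Phys. Rev. Lett.} \textbf{51} (1983), 605--608.

\bibitem{HK} M.~B.~Hastings and T.~Koma,
Spectral gap and exponential decay of correlations. \textit{Comm. Math. Phys.} \textbf{265} (2006), 781--804.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand,
On the correlation for Kac-like models in the convex case. \textit{J. Stat. Phys.} \textbf{74} (1994), 349--409.

\bibitem{JLS} S.~Jansen, E.~H.~Lieb, and R.~Seiler,
Symmetry breaking in Laughlin's state on a cylinder. \textit{Comm. Math. Phys.} \textbf{285} (2009), 503--535.

\bibitem{Jan} S.~Janson,
Normal convergence by higher semiinvariants with applications to sums of dependent random variables and random graphs.
\textit{Ann. Probab.} \textbf{16} (1988), 305--312.

\bibitem{Kil} R.~Killip,
Gaussian fluctuations for $\beta$ ensembles. \textit{Int. Math. Res. Not.} \textbf{2008}, Art. ID rnn007.

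\bibitem{LR} R.~Lachi\`eze-Rey,
From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes.
Preprint \texttt{arXiv:2606.22940}.

\bibitem{Lau} R.~B.~Laughlin,
Anomalous quantum Hall effect: an incompressible quantum fluid with fractionally charged excitations.
\textit{Phys. Rev. Lett.} \textbf{50} (1983), 1395--1398.

\bibitem{Leb} T.~Lebl\'e,
The two-dimensional one-component plasma is hyperuniform. Preprint \texttt{arXiv:2104.05109}.

\bibitem{Leb2} T.~Lebl\'e,
DLR equations, number-rigidity and translation-invariance for the two-dimensional one-component plasma. Preprint, 2024.

\bibitem{LebSer} T.~Lebl\'e and S.~Serfaty,
Fluctuations of two dimensional Coulomb gases. \textit{Geom. Funct. Anal.} \textbf{28} (2018), 443--508.

\bibitem{Lebo} J.~L.~Lebowitz,
Charge fluctuations in Coulomb systems. \textit{Phys. Rev. A} \textbf{27} (1983), 1491--1494.

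\bibitem{LS} M.~Lewin and R.~Seiringer,
Strongly correlated phases in rapidly rotating Bose gases. \textit{J. Stat. Phys.} \textbf{137} (2009), 1040--1062.

\bibitem{MY} Ph.~A.~Martin and T.~Yalcin,
The charge fluctuations in classical Coulomb systems. \textit{J. Stat. Phys.} \textbf{22} (1980), 435--463.

\bibitem{NS} B.~Nachtergaele and R.~Sims,
Lieb--Robinson bounds and the exponential clustering theorem. \textit{Comm. Math. Phys.} \textbf{265} (2006), 119--130.

\bibitem{NWY} B.~Nachtergaele, S.~Warzel, and A.~Young,
Spectral gaps and incompressibility in a $\nu=1/3$ fractional quantum Hall system.
\textit{Comm. Math. Phys.} \textbf{383} (2021), 1093--1149.

\bibitem{OAI} OpenAI,
A Fock-space inequality and the Laughlin spectral gap. Preprint, 2026 (cited from memory).

\bibitem{Rou} N.~Rougerie,
On the Laughlin function and its perturbations. Preprint \texttt{arXiv:1906.11656}.

\bibitem{WY} S.~Warzel and A.~Young,
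A bulk spectral gap in the presence of edge states for a truncated pseudopotential.
\textit{Ann. Henri Poincar\'e} \textbf{24} (2023), 133--178.

\end{thebibliography}
\end{document}
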